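\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\def\PP{{\mathbb P}}
\def\AA{{\mathbb A}}
\def\O{{\mathcal O}}
\def\C{{\mathcal C}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\U{{\mathcal U}}
\def\X{{\mathcal X}}
\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}
\def\ev{\operatorname{ev}}
\def\lto{\longrightarrow}

\title{Separable Chains of Rational Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth projective variety in any characteristic is separably rationally connected if its generic point can be joined to a constant point by a chain of rational curves defined over a separable extension of the function field. In particular, smooth projective $\AA^1$-connected varieties are separably rationally connected. We deduce that all smooth specializations of retract rational varieties are separably rationally connected, and that rationality of smooth projective threefolds is preserved by specialization in positive and in mixed characteristic.
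\end{abstract}
\maketitle

\section*{Introduction}

Our aim is to show that chains of rational curves detect separable rational connectedness. A smooth projective variety is called separably rationally connected if it contains a very free rational curve, i.e.\ a rational curve on which the tangent bundle is ample. In characteristic zero Koll\'ar, Miyaoka and Mori proved that this holds as soon as two general points can be joined by a chain of rational curves \cite{KMM}. Chains survive in a limit, so their theorem also shows that the property is closed in smooth families. In characteristic $p$ their theorem is false, because there are unirational surfaces of general type \cite{Shi}. Yet it is very free curves that are needed in applications, such as the existence of sections over curves \cite{dJS}.

The chains on these surfaces exist only over inseparable extensions of the function field. Consider instead the varieties on which any two points over any field are joined by a chain defined over that field. They are called universally $R$-trivial, and they are the $\AA^1$-connected varieties of motivic homotopy theory \cite{AM, KS}. This class contains all retract rational varieties and is stable under smooth specialization. Its members are rationally chain connected and have universally trivial Chow group of zero-cycles, hence they carry no nonzero differential forms of positive degree \cite{To}. As far as we know, it has remained open whether they are separably rationally connected. The known criteria for very free curves in characteristic $p$ need other input, such as stability of the tangent bundle \cite{Ti, STZ}.

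The same difficulty appears in the specialization problem for rationality. In characteristic zero this problem was solved by de Fernex and Fusi for threefolds \cite{dFF}, and by Kontsevich and Tschinkel in general \cite{KT}, after the work of Nicaise and Shinder on stable rationality \cite{NS}. The last two proofs rely on weak factorization. The argument of \cite{dFF} works in characteristic $p$, but only if the special fibre is assumed to be separably rationally connected.

We prove that inseparability is the only reason for the failure of the Koll\'ar--Miyaoka--Mori theorem (Theorem \ref{main} and Corollary \ref{cor-src}). Hence smooth projective $\AA^1$-connected varieties are separably rationally connected over every field (Corollary \ref{cor-A1}). We then show that a smooth reduction modulo $p$ of a variety is separably rationally connected if the variety is retract rational, or has a unirational parametrization of degree prime to $p$ (Theorem \ref{main2}). This removes the assumption from \cite{dFF} and solves the specialization problem for rationality of smooth projective threefolds in positive and mixed characteristic (Corollary \ref{cor-three}). In the last section we allow the special fibre to be singular.

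The proof uses the smoothing of combs, which goes back to \cite{KMM}, in the form given to it by Graber, Harris and Starr \cite{GHS}. The positive part of the tangent bundle along free curves, which we follow along a chain, was studied in characteristic $p$ by Shen \cite{Sh}. We do not decide whether $\AA^1$-connected varieties are retract rational, nor whether rationality specializes in dimension four and higher.

\section{Free curves and $R$-equivalence}

Let $k$ be an algebraically closed field of arbitrary characteristic. All varieties are irreducible. We start with the standard notions related to rational curves (see \cite{Ko1}).

Let $X$ be a smooth quasi-projective variety of dimension $n$ over $k$. For a morphism $f\colon\PP^1\to X$ we write $f^*T_X\cong\O(a_1)\oplus\dots\oplus\O(a_n)$.

\begin{definition}
The morphism $f$ is {\sf free} if all $a_i\geqslant 0$, and {\sf very free} if all $a_i>0$. For a free $f$ we denote by $r(f)$ the number of positive $a_i$. The {\sf positive rank} $r(X)$ is the maximum of $r(f)$ over all free $f$.
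\end{definition}

Note that constant morphisms are free. A smooth projective variety $X$ is {\sf separably rationally connected} if and only if $r(X)=n$ \cite[IV.3.7]{Ko1}. Over an arbitrary field this term refers to the extension of scalars to the algebraic closure.

Now let $X$ be a projective scheme over a field $F$ and let $L$ be a field containing $F$.

\begin{definition}
{\sf $R$-equivalence} is the equivalence relation on $X(L)$ generated by $G(0)\sim G(\infty)$ for all $F$-morphisms $G\colon\PP^1_L\to X$. We say that $X$ is {\sf universally $R$-trivial} if $X(L)$ consists of exactly one class for every $L$.
\end{definition}

By the {\sf dimension} of a point $z\in X(L)$ we mean the dimension of the closure of its image in $X$. If $X$ is a variety and $L$ contains the function field $F(X)$, then the generic point defines an element $\eta\in X(L)$.

The link with $\AA^1$-homotopy theory is given by a theorem of Asok and Morel.

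\begin{theorem}\cite[Th.~2.4.3]{AM}\label{th-AM}
Let $X$ be a smooth projective variety over $F$. For every finitely generated separable extension $L$ of $F$, the set $\pi_0^{\AA^1}(X)(L)$ is the set of $R$-equivalence classes in $X(L)$.
\end{theorem}

Our main result expresses the positive rank through $R$-equivalence.

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety of dimension $n$ over $k$ and let $d\geqslant 0$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $r(X)\geqslant n-d$;
\item[(ii)] over some finite separable extension of $k(X)$, the point $\eta$ is $R$-equivalent to a point of dimension at most $d$;
\item[(iii)] the same holds over some separable extension of $k(X)$.
\end{itemize}
\end{theorem}

The case $d=0$ leads to a version of the Koll\'ar--Miyaoka--Mori theorem that is valid in all characteristics.

\begin{corollary}\label{cor-src}
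For a smooth projective variety $X$ over $k$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] $X$ is separably rationally connected;
\item[(ii)] $X(L)$ is a single $R$-equivalence class for every separably closed field $L\supset k$;
\item[(iii)] there are a variety $Y$ and morphisms $G_1,\dots,G_m\colon Y\times\PP^1\to X$ with $G_i(-,\infty)=G_{i+1}(-,0)$ such that the morphism
$$
(G_1(-,0),\,G_m(-,\infty))\colon Y\lto X\times X
$$
is dominant and separable.
\end{itemize}
\end{corollary}

\begin{corollary}\label{cor-A1}
Let $X$ be a smooth projective variety over an arbitrary field. If $X$ is $\AA^1$-connected or universally $R$-trivial, then it is separably rationally connected.
\end{corollary}

\begin{remark}{\rm
Separability cannot be omitted from Theorem \ref{main}. The Fermat surface of degree $p+1$ in characteristic $p\geqslant 3$ is unirational \cite{Shi}, so $\eta$ is $R$-equivalent to a $k$-point over a finite extension of its function field. Its canonical class is nef, so its positive rank is zero. In Corollary \ref{cor-A1} one cannot replace $R$-equivalence by rational equivalence of zero-cycles, as the Barlow surface shows \cite{ACP}.
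}\end{remark}

The second theorem concerns families. Recall that a variety $X$ is {\sf retract rational} if the identity of a dense open subset of $X$ factors through an open subset of an affine space. Rational and stably rational varieties have this property.

\begin{theorem}\label{main2}
Let $A$ be a discrete valuation ring of residue characteristic $p>0$. Let $\X\to\Spec A$ be a smooth projective morphism whose geometric generic fibre $X$ and geometric special fibre $X_0$ are connected of dimension $n$. Suppose that the generic point of $X$ is $R$-equivalent to a point of dimension at most $d$ over an extension of the function field of finite degree prime to $p$. Then $r(X_0)\geqslant n-d$. In particular:
\begin{itemize}
\item[(i)] if $X$ is retract rational, or there is a dominant rational map $\PP^n\dashrightarrow X$ of degree prime to $p$, then $X_0$ is separably rationally connected;
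\item[(ii)] if $X$ is birational to a product $Y\times\PP^m$, then $r(X_0)\geqslant m$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor-three}
Let $\X\to\Spec A$ be a smooth projective family of threefolds over a discrete valuation ring of positive or mixed characteristic. If the geometric generic fibre is rational, then the geometric special fibre is rational.
\end{corollary}

The inner components of a chain need not be free, and their deformations may be obstructed. So we do not try to smooth the chain. Instead we define in Section \ref{sec:trans} a property of subspaces of tangent spaces, and show in Section \ref{sec:combs} that vector fields along any rational curve carry this property from one point of the curve to another. This gives Theorem \ref{main}. Theorem \ref{main2} is deduced from it in Section \ref{sec:spec}.

\section{Transversal subspaces}\label{sec:trans}

In this section $X$ is a smooth quasi-projective variety over $k$. We use the basic deformation theory of morphisms from \cite[II.1, II.3]{Ko1}.

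Free morphisms form an open subscheme $M\subset\Hom(\PP^1,X)$. It is smooth, and its tangent space at $f$ is $H^0(f^*T_X)$. For every $t\in\PP^1(k)$ the evaluation morphism $\ev_t\colon M\to X$ is smooth, with differential $\sigma\mapsto\sigma(t)$.

Let $f$ be free and put $x=f(0)$. The summands of positive degree form a canonical subbundle of $f^*T_X$, which we call the positive part. Denote by $D(f)\subset T_xX$ its fibre at $0$. Thus $\dim D(f)=r(f)$. The splitting of $f^*T_X$ gives three descriptions of this subspace:
\begin{align}
D(f)&=\{\sigma(0)\mid \sigma\in H^0(f^*T_X),\ \sigma(\infty)=0\},\label{eq:D1}\\
D(f)&=\{\sigma'(0)\mid \sigma\in H^0(f^*T_X),\ \sigma(0)=0\},\label{eq:D2}\\
D(f)^{\perp}&=\{\alpha(0)\mid \alpha\in H^0(f^*\Omega^1_X)\}.\label{eq:D3}
\end{align}
Here $\sigma'(0)$ is the value at $0$ of $\sigma/t$, where $t$ is the coordinate on $\PP^1$.

\begin{definition}
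A subspace $W\subset T_xX$ is {\sf transversal} if there is a free morphism $f$ such that $f(0)=x$ and $W+D(f)=T_xX$.
\end{definition}

The whole space $T_xX$ is transversal, since we may take $f$ constant. For every transversal subspace $W$ we have
\begin{equation}\label{eq:rank}
r(X)\geqslant \dim X-\dim W.
\end{equation}

Given a morphism $g\colon\PP^1\to X$ and a subspace $V\subset H^0(g^*T_X)$, we write $V(t)\subset T_{g(t)}X$ for the space of values at $t$ of the sections in $V$. We do not assume that $g$ is free.

\begin{lemma}\label{lemma-open}
If $V(0)$ is transversal, then $V(t)$ is transversal for all but finitely many $t\in\PP^1(k)$.
\end{lemma}
\begin{proof}
For a free $f$ we have $H^1(f^*T_X(-\infty))=0$. So the spaces $H^0(f^*T_X(-\infty))$ are the fibres of a vector bundle $\E$ on $M$. By \eqref{eq:D1}, evaluation at $0$ is a map $\E\to\ev_0^*T_X$ whose image at $f$ is $D(f)$.

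Consider the scheme $M_g$ of pairs $(f,t)\in M\times\PP^1$ with $f(0)=g(t)$. The condition $V(t)+D(f)=T_{g(t)}X$ says that the map of vector bundles $(V\otimes\O)\oplus\E\to T_X$, pulled back to $M_g$, is surjective at $(f,t)$. Hence it defines an open subset of $M_g$, which is nonempty by assumption. The projection $M_g\to\PP^1$ is a base change of $\ev_0$, so it is smooth. Therefore the image of this subset is open and nonempty.
\end{proof}

\begin{lemma}\label{lemma-direction}
Let $W\subset T_xX$ be transversal and let $\alpha$ be a nonzero linear form on $T_xX$ that vanishes on $W$. Then there is a free morphism $h$ such that $h(0)=x$ and $\alpha(h'(0))\neq 0$.
\end{lemma}
\begin{proof}
Choose a free $f$ with $f(0)=x$ and $W+D(f)=T_xX$. Then $\alpha$ is nonzero on $D(f)$. The scheme $\ev_0^{-1}(x)$ is smooth, and its tangent space at $f$ consists of the sections $\sigma$ of $f^*T_X$ that vanish at $0$. The formula $h\mapsto\alpha(h'(0))$ defines a regular function on this scheme, whose differential at $f$ is $\sigma\mapsto\alpha(\sigma'(0))$. This differential is nonzero by \eqref{eq:D2}. As the scheme is reduced, the function is nonzero at some closed point.
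\end{proof}

\section{Combs and the proof of Theorem \ref{main}}\label{sec:combs}

We first recall the description of the normal bundle of a comb (see \cite[Lemma 2.6]{GHS}). Let
$$
C=C_0\cup C_1\cup\dots\cup C_m
$$
be a union of smooth rational curves in a smooth variety. Suppose that the teeth $C_1,\dots,C_m$ are pairwise disjoint, and that each $C_i$ meets the handle $C_0$ at one point $q_i$, where the two curves have distinct tangent lines. Then $C$ is nodal, and its normal sheaf $N_C$ is locally free.

In suitable formal coordinates at $q_i$ the ideal of $C$ is $(uv,w_1,\dots,w_s)$ and the ideal of $C_0$ is $(v,w_1,\dots,w_s)$. So $N_C^{\vee}|_{C_0}$ is generated there by $u\,dv,dw_1,\dots,dw_s$. In other words, $N_C^{\vee}|_{C_0}$ is the subsheaf of $N_{C_0}^{\vee}$ formed by the sections whose value at each $q_i$ annihilates the tangent line of $C_i$. Dually, there is an exact sequence
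\begin{equation}\label{eq:normal}
0\lto N_{C_0}\lto N_C|_{C_0}\lto\bigoplus_{i=1}^m T^1_i\lto 0,
\end{equation}
where $T^1_i$ has length one and is supported at $q_i$. A first order deformation of $C$, i.e.\ a section of $N_C$, smooths the node $q_i$ if and only if its image in $T_i^1$ is nonzero. In the same way $N_{C_i}$ is a subsheaf of $N_C|_{C_i}$ of colength one for $i\geqslant 1$.

The next proposition says that the finite set of exceptions in Lemma \ref{lemma-open} is empty. All our results rest on it.

\begin{proposition}\label{prop-key}
Let $X$ be a smooth quasi-projective variety over $k$, let $g\colon\PP^1\to X$ be any morphism, and let $V\subset H^0(g^*T_X)$ be a subspace. If $V(0)$ is transversal, then $V(\infty)$ is transversal.
\end{proposition}
\begin{proof}
In order to work with embedded curves, put $X'=X\times\PP^3$ and fix a linear embedding $\iota\colon\PP^1\to\PP^3$. Let $C_0\subset X'$ be the image of the closed embedding $(g,\iota)$. We identify $C_0$ with $\PP^1$ and denote by $P\in X'$ the image of $\infty$. Put $W=V(\infty)$ and regard it as a subspace of $T_PX'=T_{g(\infty)}X\oplus T_{\iota(\infty)}\PP^3$.

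\smallskip
{\it Step 1. The choice of teeth.}
Consider the finite-dimensional space
$$
\Lambda=\{\xi\in H^0(C_0,N_{C_0}^{\vee})\mid \xi(\infty)\text{ annihilates }W\}.
$$
We write its elements as $\xi=(\alpha,\beta)$ with $\alpha\in H^0(g^*\Omega^1_X)$ and $\beta\in H^0(\iota^*\Omega^1_{\PP^3})$. For $\sigma\in V$ the pairing $\alpha(\sigma)$ is a regular function on $\PP^1$ that vanishes at $\infty$, so it is zero. Thus $\alpha(t)$ annihilates $V(t)$ for every $t$.

By a tooth at a point $t\neq\infty$ we mean the image of $(h,\lambda)\colon\PP^1\to X'$, where $h$ is free with $h(0)=g(t)$, and $\lambda$ is a linear embedding with $\lambda(0)=\iota(t)$ and $\lambda(\PP^1)\neq\iota(\PP^1)$. A tooth is a smooth rational curve that meets $C_0$ only at $t$. Its tangent vector $(h'(0),\lambda'(0))$ is not tangent to $C_0$. We say that the tooth {\sf detects} $\xi$ if $\xi(t)$ is nonzero on this vector.

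Suppose that finitely many teeth have been chosen, and let $\xi=(\alpha,\beta)\in\Lambda$ be nonzero. We claim that $\xi$ is detected by a tooth disjoint from the chosen ones. By Lemma \ref{lemma-open} we can take $t\neq\infty$, different from the earlier points of attachment, such that $\xi(t)\neq 0$ and $V(t)$ is transversal. A general line through $\iota(t)$ misses the lines of the earlier teeth. If $\beta(t)\neq 0$, take $h$ constant and $\lambda$ general. If $\beta(t)=0$, then $\alpha(t)$ is a nonzero form vanishing on $V(t)$. In this case take $h$ from Lemma \ref{lemma-direction} and $\lambda$ general. This proves the claim.

The elements of $\Lambda$ that are not detected by any tooth of a given set form a linear subspace. So, by the claim, finitely many disjoint teeth suffice to detect all nonzero elements of $\Lambda$. Choose two such sets of teeth, disjoint from each other. We obtain a comb $C=C_0\cup C_1\cup\dots\cup C_m$ with the following property:
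\begin{equation}\label{eq:twice}
\text{every nonzero element of $\Lambda$ is detected by at least two teeth of $C$.}
\end{equation}

\smallskip
{\it Step 2. The normal bundle.}
Let us show that
\begin{itemize}
\item[(a)] $H^1(C,N_C(-P))=0$;
\item[(b)] some section of $N_C(-P)$ has nonzero image in every $T^1_i$;
\item[(c)] evaluation at $P$ defines an injection $H^0(C,N_C^{\vee})\to W^{\vee}$.
\end{itemize}
Put $E=N_C|_{C_0}$, and let $E_i$ be the kernel of the map $E\to T^1_i$ from \eqref{eq:normal}. The global sections of $E^{\vee}$ are the sections of $N_{C_0}^{\vee}$ that are detected by no tooth. The global sections of $E_i^{\vee}$ are those detected by no tooth other than $C_i$. A section that vanishes at $P$ belongs to $\Lambda$. Hence \eqref{eq:twice} gives $H^0(E^{\vee}(-P))=H^0(E_i^{\vee}(-P))=0$. By Serre duality on $\PP^1$,
\begin{equation}\label{eq:handle}
H^1(E(-P))=H^1(E_i(-P))=0.
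\end{equation}

The restriction of $T_{X'}$ to a tooth $C_i$ is $h^*T_X\oplus\lambda^*T_{\PP^3}$, which is globally generated. So $N_{C_i}$ is globally generated and $H^1(N_{C_i}(-q_i))=0$. Since $N_{C_i}$ has finite colength in $N_C|_{C_i}$, we obtain the first of the equalities
\begin{equation}\label{eq:tooth}
H^1(N_C|_{C_i}(-q_i))=0,\qquad H^0(N_C^{\vee}|_{C_i}(-q_i))=0.
\end{equation}
The second one is Serre dual to it. Now consider the exact sequence
$$
0\lto\bigoplus_{i=1}^m N_C|_{C_i}(-q_i)\lto N_C(-P)\lto E(-P)\lto 0.
$$
Together with \eqref{eq:handle} and \eqref{eq:tooth} it gives (a), and it shows that $H^0(N_C(-P))$ surjects onto $H^0(E(-P))$. The latter space surjects onto each $T^1_i$, because $H^1(E_i(-P))=0$. As $k$ is infinite, (b) follows.

Finally, take a section in the kernel of the map in (c). Its restriction to $C_0$ is an element of $\Lambda$ detected by no tooth, so it is zero. Then the section vanishes at all the nodes, and it vanishes on the teeth by \eqref{eq:tooth}. This proves (c).

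\smallskip
{\it Step 3. Smoothing.}
We show that (a) and (c) also hold for some smooth rational curve $C'\subset X'$ through $P$. If $m=0$, take $C'=C$. Suppose that $m>0$.

By (a), we have $H^1(N_C)=0$, and $N_C$ is generated by global sections at $P$. So the Hilbert scheme of $X'$ is smooth at $[C]$ with tangent space $H^0(N_C)$ \cite[I.2]{Ko1}. The universal curve $\U$ is smooth at the point $([C],P)$, and the differential of $\U\to X'$ is surjective there. Hence the fibre of $\U\to X'$ over $P$ is smooth at this point, with tangent space $H^0(N_C(-P))$. In this fibre choose a smooth locally closed curve $B$ through $b_0=([C],P)$, tangent to a section as in (b).

We get a flat family $\pi\colon\C\to B$ of curves $C_b\subset X'$ passing through $P$, with $C_{b_0}=C$, in which every node of $C$ is smoothed. After shrinking $B$, all $C_b$ with $b\neq b_0$ are smooth and connected of genus zero. By semicontinuity, (a) holds for a general $C_b$.

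The conormal sheaf of $\C$ in $X'\times B$ is locally free, and it restricts to $N_{C_b}^{\vee}$ on each fibre. Let $\F$ be its direct image under $\pi$. This is a vector bundle on the curve $B$. The natural map $\F\otimes k(b)\to H^0(N_{C_b}^{\vee})$ is injective for all $b$ and bijective for general $b$. Evaluation along $\{P\}\times B$ gives a map of vector bundles $\F\to W^{\vee}\otimes\O_B$. By (c), it is injective on the fibre at $b_0$, hence on a general fibre. So (c) holds for a general $C_b$, and we take $C'$ to be such a curve.

\smallskip
{\it Step 4. Conclusion.}
Identify $C'$ with $\PP^1$ so that $P$ corresponds to $0$, and let $f\colon\PP^1\to X$ be the projection. Then $f(0)=g(\infty)$. Property (a) and the exact sequence
$$
0\lto T_{C'}\lto T_{X'}|_{C'}\lto N_{C'}\lto 0
$$
give $H^1(T_{X'}|_{C'}(-P))=0$. The bundle $f^*T_X$ is a direct summand of $T_{X'}|_{C'}$, so $f$ is free.

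By \eqref{eq:D3}, a linear form that annihilates $W+D(f)$ equals $\alpha(0)$ for some $\alpha\in H^0(f^*\Omega^1_X)$. Since $H^0(\Omega^1_{C'})=0$, the section $(\alpha,0)$ of $\Omega^1_{X'}|_{C'}$ lies in $N_{C'}^{\vee}$. It annihilates $W$ at $P$, so it is zero by (c). Therefore $W+D(f)=T_{g(\infty)}X$.
\end{proof}

For chains this gives a criterion that involves only first order data.

\begin{corollary}\label{cor-chain}
Let $X$ be a smooth quasi-projective variety over $k$. Let $g_1,\dots,g_m\colon\PP^1\to X$ be morphisms with $g_i(\infty)=g_{i+1}(0)$, and let $V_i\subset H^0(g_i^*T_X)$ be subspaces with $V_i(\infty)=V_{i+1}(0)$. If $V_1(0)=T_{g_1(0)}X$, then
$$
r(X)\geqslant\dim X-\dim V_m(\infty).
$$
\end{corollary}
\begin{proof}
The subspace $V_1(0)$ is transversal. Apply Proposition \ref{prop-key} to $g_1,\dots,g_m$ in turn, and then use \eqref{eq:rank}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
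(i)$\Rightarrow$(ii) Take a free $f$ with $r(f)\geqslant n-d$. Let $Z\subset X$ be a smooth locally closed subvariety through $f(\infty)$ whose tangent space at this point is complementary to the fibre at $\infty$ of the positive part of $f^*T_X$. Then $\dim Z\leqslant d$. The scheme $\ev_{\infty}^{-1}(Z)\subset M$ is smooth, and its tangent space at $f$ consists of the sections $\sigma$ with $\sigma(\infty)\in T_{f(\infty)}Z$.

Every vector in $T_{f(0)}X$ is the value at $0$ of a section of $f^*T_X$. By adding a section of the positive part that vanishes at $0$, we can make its value at $\infty$ tangent to $Z$. Hence $\ev_0\colon\ev_{\infty}^{-1}(Z)\to X$ is smooth at $f$, and there is a locally closed subvariety $Y\subset\ev_{\infty}^{-1}(Z)$ that is \'etale over $X$. Over the field $k(Y)$ the universal morphism joins $\eta$ to a point of $Z$.

(ii)$\Rightarrow$(iii) There is nothing to prove.

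(iii)$\Rightarrow$(i) A chain that joins $\eta$ to a point of dimension at most $d$ is defined over a finitely generated subextension, which is again separable over $k(X)$. So we can spread the chain out. We obtain a smooth variety $Y$ and morphisms $G_1,\dots,G_m\colon Y\times\PP^1\to X$ with $G_i(-,\infty)=G_{i+1}(-,0)$, such that $G_1(-,0)$ is smooth and the image of $G_m(-,\infty)$ has closure $Z$ of dimension at most $d$.

Choose $y\in Y(k)$ such that $G_m(y,\infty)$ is a smooth point of $Z$. Put $g_i=G_i(y,-)$. The differential of $G_i$ in the direction of $Y$ is a linear map $T_yY\to H^0(g_i^*T_X)$; let $V_i$ be its image. Then $V_i(t)$ is the image of the differential of $G_i(-,t)$ at $y$. So $V_1(0)=T_{g_1(0)}X$ and $V_i(\infty)=V_{i+1}(0)$, while $V_m(\infty)$ is tangent to $Z$. Corollary \ref{cor-chain} gives $r(X)\geqslant n-d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-src}]
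The implications from (i) to (ii) and (iii) are well known. Indeed, for distinct $x,x'\in X(L)$ there is a very free morphism $f$ over the algebraic closure of $L$ with $f(0)=x$ and $f(\infty)=x'$ \cite[IV.3.9]{Ko1}. The $L$-scheme of morphisms with these two values is smooth at $f$, because $H^1(f^*T_X(-2))=0$. So it has a point over the separably closed field $L$. The same vanishing shows that $(\ev_0,\ev_{\infty})\colon M\to X\times X$ is smooth at any very free morphism, which gives (iii) with $m=1$.

To see that (ii) implies (i), apply Theorem \ref{main} with $d=0$ to the separable closure of $k(X)$.

Assume (iii). At a general point $y\in Y(k)$ the differential of $Y\to X\times X$ is surjective. Let $V\subset T_yY$ be the kernel of the differential of $G_m(-,\infty)$. Put $g_i=G_i(y,-)$, and let $V_i$ be the image of $V$ in $H^0(g_i^*T_X)$. Then $V_1(0)=T_{g_1(0)}X$ and $V_m(\infty)=0$, so (i) follows from Corollary \ref{cor-chain}.
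\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-A1}]
Let $F$ be the ground field. Since $X$ is smooth, $F(X)$ is separable over $F$. By the definition or by Theorem \ref{th-AM}, the variety $X$ has an $F$-point, and this point is $R$-equivalent to $\eta$ over $F(X)$. In particular, $X$ is geometrically irreducible. It remains to extend scalars to the algebraic closure of $F$ and to apply Theorem \ref{main} with $d=0$.
\end{proof}

\section{Specialization and the proof of Theorem \ref{main2}}\label{sec:spec}

We need the compatibility of $R$-equivalence with specialization, which is due to Koll\'ar and Madore \cite{Ko3, Mad}. Our residue fields are imperfect, so we include the argument.

\begin{lemma}\label{lemma-spec}
Let $O$ be a discrete valuation ring with fraction field $L$ and residue field $\ell$, and let $\X$ be a projective $O$-scheme. Then the reduction map $\X(L)=\X(O)\to\X(\ell)$ respects $R$-equivalence.
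\end{lemma}
\begin{proof}
A morphism $G\colon\PP^1_L\to\X_L$ extends to a morphism $S\to\X$, where $S$ is obtained from the regular two-dimensional scheme $\PP^1_O$ by successive blow-ups of closed points. The points $0$ and $\infty$ extend to sections of $S$ over $O$. So it is enough to show that all $\ell$-points of the special fibre of $S$ are $R$-equivalent.

This is true for $\PP^1_O$. Suppose that it is true for $S$, and let $S'\to S$ be the blow-up of a closed point. Every $\ell$-morphism from $\PP^1_{\ell}$ to the special fibre of $S$ lifts to $S'$. The fibre of $S'$ over an $\ell$-point of $S$ is either an $\ell$-point or $\PP^1_{\ell}$. So a chain in $S$ can be lifted component by component and then connected within the fibres. Thus the statement is true for $S'$.
\end{proof}

The next proposition is where the degree prime to $p$ is used.

\begin{proposition}\label{prop-spec}
Let $A$ be a complete discrete valuation ring with algebraically closed residue field $k$ of characteristic $p>0$. Let $\X$ be a flat projective $A$-scheme whose geometric generic fibre $X$ and special fibre $X_0$ are integral. Suppose that the generic point of $X$ is $R$-equivalent to a point of dimension at most $d$ over an extension of the function field of finite degree prime to $p$. Then the generic point of $X_0$ is $R$-equivalent to a point of dimension at most $d$ over a finite separable extension of $k(X_0)$.
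\end{proposition}
\begin{proof}
Let $K$ be the fraction field of $A$. The field extension and the chain in the hypothesis are defined over a finite extension of $K$. The integral closure of $A$ in a finite extension is again a complete discrete valuation ring with residue field $k$. So we may assume that there are an extension $L$ of $K(\X_K)$ of degree prime to $p$, a closed subvariety $Z\subset\X_K$ with $\dim Z\leqslant d$, and a point $z\in Z(L)$ that is $R$-equivalent to $\eta$ in $\X_K(L)$.

The local ring of $\X$ at the generic point of $X_0$ is a discrete valuation ring with fraction field $K(\X_K)$ and residue field $k(X_0)$. The extension $L/K(\X_K)$ is separable, since its degree is prime to $p$. Therefore
$$
[L:K(\X_K)]=\sum_j e_jf_j,
$$
where $e_j$ and $f_j$ are the ramification indices and residue degrees of the extensions of the valuation to $L$. At least one $f_j$ is prime to $p$. Let $O\subset L$ be the corresponding valuation ring. Its residue field $\ell$ is a finite separable extension of $k(X_0)$.

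Apply Lemma \ref{lemma-spec} to $\X\times_A O$. The reduction of $\eta$ is the generic point of $X_0$. The reduction of $z$ lies in the special fibre of the closure of $Z$ in $\X$. This closure is flat over $A$, so its special fibre has dimension at most $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The positive rank does not change under an extension of algebraically closed fields. The hypothesis on $X$ is preserved by such an extension. So we may replace $A$ by a complete discrete valuation ring with algebraically closed residue field that dominates it. The inequality $r(X_0)\geqslant n-d$ now follows from Proposition \ref{prop-spec} and Theorem \ref{main}.

It remains to check the hypothesis in the special cases. Let $\varphi\colon Y\times\PP^m\dashrightarrow X$ be dominant of finite degree prime to $p$, and let $L$ be the function field of $Y\times\PP^m$. Choose a closed point $c\in\PP^m$ such that $\varphi$ is defined at the generic point of $Y\times\{c\}$. Over $L$, consider the line that joins the generic point of $\PP^m$ to $c$, with the first coordinate fixed at the generic point of $Y$. The restriction of $\varphi$ to this line extends to a morphism $\PP^1_L\to X$. It joins $\eta$ to a point of dimension at most $\dim Y=n-m$. This proves (ii) and the second case of (i).

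If $X$ is retract rational, choose a dense open subset $X^{\circ}\subset X$, an open subset $U\subset\AA^N$, and morphisms $X^{\circ}\to U\to X^{\circ}$ whose composition is the identity. Join the image of $\eta$ in $U$ to a closed point of $U$ by a line. Mapping this line back to $X$, we see that $\eta$ is $R$-equivalent to a constant point over the function field itself.
\end{proof}

The proof of Corollary \ref{cor-three} now follows the argument of \cite{dFF}. It uses two classical results, both valid in all characteristics. The first is Matsusaka's theorem: in a smooth projective family over a complete discrete valuation ring, if the geometric generic fibre is ruled, then so is the geometric special fibre \cite{Mat}, \cite[IV.1.6]{Ko1}. The second is a consequence of Castelnuovo's criterion: a smooth projective separably rationally connected surface is rational \cite[IV.3.3.5]{Ko1}.

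\begin{proof}[Proof of Corollary \ref{cor-three}]
Rationality is insensitive to extensions of algebraically closed fields. So we may again assume that $A$ is complete with algebraically closed residue field. By Matsusaka's theorem, the special fibre $X_0$ is birational to $S\times\PP^1$ for a smooth projective surface $S$. By Theorem \ref{main2}(i), the threefold $X_0$ is separably rationally connected. This is a birational property of smooth projective varieties \cite[IV.3.3]{Ko1}, so $S\times\PP^1$ contains a very free curve. Its projection to $S$ is very free. Hence $S$ is rational, and so is $X_0$.
\end{proof}

\section{Singular degenerations}\label{sec:sing}

In applications to irrationality the special fibre is usually singular. Koll\'ar \cite{Ko2} and Totaro \cite{To} obtained obstructions from differential forms on its resolution, and Chatzistamatiou and Levine used these forms to show that $p$ divides the degrees of unirational parametrizations \cite{CL}. We show that, for a resolution with universally $R$-trivial fibres, the absence of very free curves is already an obstruction. The use of such resolutions follows Colliot-Th\'el\`ene and Pirutka \cite{CP}.

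\begin{theorem}\label{th-sing}
Let $A$, $\X$ and $d$ satisfy the assumptions of Proposition \ref{prop-spec}. Let $\tau\colon Y\to X_0$ be a birational morphism from a smooth projective variety. Suppose that for every scheme point $x\in X_0$ the fibre $\tau^{-1}(x)$ is universally $R$-trivial over the residue field $k(x)$. Then $r(Y)\geqslant\dim Y-d$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop-spec}, there is a chain in $X_0$, defined over a finite separable extension $\ell$ of $k(X_0)=k(Y)$, that joins the generic point to a point $z$ of dimension at most $d$. Let $x\in X_0$ be the image of $z$. The fibre $\tau^{-1}(x)$ has a $k(x)$-point. It gives a lift $\tilde z\in Y(\ell)$ of $z$, which also has dimension at most $d$.

The map $Y(\ell(t))\to X_0(\ell(t))$ is surjective and $Y$ is projective. So every component $\PP^1_{\ell}\to X_0$ of the chain lifts to $Y$. Any two points of $Y(\ell)$ with the same image in $X_0(\ell)$ are $R$-equivalent by assumption. Hence the generic point of $Y$ is $R$-equivalent to $\tilde z$ over $\ell$, and Theorem \ref{main} applies.
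\end{proof}

The verification of the hypothesis in the proof of Theorem \ref{main2} did not use the smoothness of $X$. So the case $d=0$ gives the following statement.

\begin{corollary}
Let $A$ be a complete discrete valuation ring with algebraically closed residue field of characteristic $p>0$, and let $\X$ be a flat projective $A$-scheme with geometrically integral fibres. Suppose that the special fibre has a resolution $Y$ with universally $R$-trivial fibres, as in Theorem \ref{th-sing}, and that $Y$ is not separably rationally connected. Then the geometric generic fibre is not retract rational, and the degree of each of its unirational parametrizations is divisible by $p$.
\end{corollary}

\end{document}
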